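\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{$\Omega$-stable star flows with infinitely many attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed manifold of sufficiently large dimension carries smooth vector fields, and smooth diffeomorphisms, which are star and $\Omega$-stable in the $C^r$ topology for all $r\geq 32$ and yet have infinitely many attractors. In particular, the $C^r$ $\Omega$-stability conjecture is false for these $r$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Must a dynamical system which does not bifurcate have only finitely many attractors? This question joins two central problems. One is the finitude of attractors \cite{pa2}. The other is the {\em $\Omega$-stability conjecture}, going back to Palis and Smale \cite{ps}, \cite{sm}. It says that a system whose nonwandering dynamics is unchanged by $C^r$-small perturbations satisfies Axiom A and has no cycles.

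For $r=1$ the picture is well developed. Pliss \cite{pl} and Liao \cite{li} proved that there are finitely many sinks for {\em star systems}, those whose closed orbits are all hyperbolic and remain so after perturbation. Ma\~n\'e \cite{ma} solved the $C^1$ stability conjecture for diffeomorphisms, and Palis \cite{pa} solved its $\Omega$-version. Hayashi \cite{h2} did both for flows. Star diffeomorphisms are Axiom A by Aoki \cite{ao} and Hayashi \cite{h1}, and so are nonsingular star flows by Gan and Wen \cite{gw}. With singularities, Morales \cite{mo} obtained finitely many attractors for three-dimensional star flows away from orbit-flip homoclinic orbits. Pacifico, Yang and Yang \cite{pyy} obtained the same for generic star flows in any dimension.

These works depend on $C^1$ perturbation lemmas, and for $r\geq2$ the conjecture has remained open (see \cite{pu}). The classical sources of infinitely many attractors do not settle it. The sinks of Newhouse \cite{ne} and Berger \cite{be} are born in bifurcations, and period-doubling cascades like that of \cite{gst} require a parameter to be tuned.

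In this paper we answer the question negatively for large $r$. We first fix the terminology.

Let $M$ be a closed manifold. A vector field is {\em $C^r$ star} if all singularities and periodic orbits of all $C^r$-nearby fields are hyperbolic. It is {\em $C^r$ $\Omega$-stable} if for every $C^r$-nearby field there is a homeomorphism between the two nonwandering sets which carries oriented orbits to oriented orbits, and which tends to the inclusion as the perturbation tends to zero. For diffeomorphisms one asks for a conjugacy. A {\em sink} is a hyperbolic attracting closed orbit. Every sink is an attractor, and an Axiom A system has finitely many of them.

\begin{maintheorem}
Every closed manifold of sufficiently large dimension carries a $C^\infty$ vector field, and a $C^\infty$ diffeomorphism, which have infinitely many sinks and are $C^r$ star and $C^r$ $\Omega$-stable for every $32\leq r\leq\infty$.
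\end{maintheorem}

Thus the $C^r$ $\Omega$-stability conjecture fails for flows and for diffeomorphisms. So do the $C^r$ versions of the theorems of Pliss--Liao, Aoki--Hayashi and Gan--Wen, the last because the suspension of our diffeomorphism has no singularities. Apart from finitely many hyperbolic orbits, the nonwandering set of the diffeomorphism consists of one sink of period $n^j$ and one saddle of period $n^{j+1}$ for each $j\geq0$, together with an $n$-adic adding machine. This holds for every nearby diffeomorphism, with the same $n$.

The proof produces a renormalization with no unstable direction. We build a map $P$ having a cycle of small boxes, on which it applies a sequence of elementary maps whose rescaled composition is $P$ again. The sequence measures its own errors and cancels them to first order. For this to work, all occurrences of one elementary map must have the same error. We achieve this by hiding the position in the sequence from every function of few coordinates.

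Several ideas come from elsewhere. Self-simulation with error correction is due to G\'acs \cite{ga} for cellular automata (see also \cite{drs}), and the self-description is the classical one of Kleene and von Neumann. The hiding follows the private circuits of \cite{isw} and uses Barrington's commutators \cite{ba}. First-order cancellation of systematic errors is familiar in quantum control \cite{kv}. Turaev \cite{tu} showed that renormalized iterates can approximate arbitrary diffeomorphisms, and our Lemma \ref{approx} is a real version of \cite{al}.

The dimension we need is very large, and we have not optimized the number $32$. We do not prove structural stability on the whole manifold, since we do not control how the invariant manifolds of the saddles meet. That question, and the range $2\leq r<32$, are left open here.

\section{Proof}

\noindent
Put $r=32$. Let $D$ be a large even integer, chosen last, and put
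$$
J=\lfloor\sqrt D\rfloor,\qquad s=5^{-J},\qquad k=s^{-2}.
$$
We number the coordinates of $\R^D$ from $0$ to $D-1$, use the maximum norm, and write $Q_a=[-a,a]^D$. A quantity is {\em bounded} if it has a bound independent of $D$. It is {\em moderate} if it is at most $D^C$ with $C$ bounded. {\em The symbol $O(\cdot)$ always allows a moderate factor.} Such factors are absorbed by any positive power of $s$. We write $\Phi^*E=(D\Phi)^{-1}E\circ\Phi$ for the pull-back of a vector field.

We start with the elementary maps. The {\em basic letters} are the following maps of a variable $v\in\R^D$ and their inverses. Here $i\neq j$, $0\leq a\leq J^2$, and coordinates not shown are unchanged:
$$
\begin{array}{ll}
t_i:\ v_i\mapsto v_i+s, & h_{i,a}:\ v_i\mapsto 2^{5^{-a}}v_i,\\[2pt]
\sigma_{ij}:\ (v_i,v_j)\mapsto(-v_i,-v_j),\qquad & N_{ij}:\ v_j\mapsto 2^{v_i}v_j.
\end{array}
$$
We abbreviate $h_i=h_{i,0}$. The remaining {\em letters} are the identity $o$, the maps
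$$
d:\ v_i\mapsto \frac{v_i}{\sqrt{1+v_i^2/81}}\ \mbox{ for all }i,
\qquad
w_Y:\ v\mapsto v+s^9Y(v/s),
$$
and their local inverses. Here $Y$ is any monomial vector field of degree between $1$ and $8$. There are moderately many letters. They preserve orientation and have bounded derivatives of each order near $0$.

A {\em word} $A=\ell_1\cdots\ell_j$ is executed from left to right. Its {\em value}, also denoted by $A$, is $\ell_j\circ\cdots\circ\ell_1$ written in the variable $y=v/s$. In this variable $t_i$ is a unit translation, $N_{ij}$ multiplies $y_j$ by $2^{sy_i}$, and $w_Y=\id+s^8Y$. A word is {\em closed} if its value is the identity. We write $A[\omega]$ for the word $A\omega A^{-1}$.

An {\em error} is a family $e=(e_\ell)$ of polynomial vector fields of degree less than $r$ in $v$, one for each letter. Put $E_\ell(y)=e_\ell(sy)/s$ and
$$
c(A)=\sum_{i=1}^{j}(\ell_1\cdots\ell_{i-1})^*E_{\ell_i}.
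$$
If every $\ell$ is replaced by $\ell\circ(\id+e_\ell)$, then $A$ becomes $A\circ(\id+c(A))$ to first order. For closed $\omega$ we have
\begin{equation}\label{cocycle}
c(AA')=c(A)+A^*c(A'),\qquad c(A[\omega])=A^*c(\omega)+c(A[\emptyset]).
\end{equation}
All of this is linear in $e$, so we assume for now that the coefficients of $e$ are at most $1$ in modulus. Estimates for fields in $y$ are in the $C^{r+1}$ norm on any bounded cube.

The {\em relations} are the following closed words: $o$, the words $\ell\ell^{-1}$, the commutators of commuting basic letters, and the words expressing the identities
\begin{gather*}
h_i\circ t_i=t_i^2\circ h_i,\qquad \sigma_{ij}\circ t_i=t_i^{-1}\circ\sigma_{ij},\qquad h_{i,a}^5=h_{i,a-1},\\
N_{ij}\circ t_i=t_i\circ h_{j,J}\circ N_{ij},\qquad N_{ij}\circ h_i=h_i\circ N_{ij}^2.
\end{gather*}
A {\em probe} is a word $t^x[A]$, where $A$ is a relation or is empty, and $t^x$ is the standard word translating by a vector $x\in\mathbb{N}^D$ with $\sum x_i\leq3$. The {\em readings} of $e$ are the coordinates of the vectors $c(\omega)(0)$, for all probes $\omega$. Let $\rho=O(s^{-1})$ be the largest modulus of a reading.

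A field $V$ depending linearly on $e$ is {\em visible} if $V=O(\rho+s^3)$ and $V$ differs by $O(s^3)$ from its Taylor polynomial of degree $7$ at $0$. The first lemma says that the readings determine the error up to a change of coordinates.

\begin{lemma}\label{rigid}
The field $c(A)$ is visible for every relation or probe $A$. There is a polynomial field $B=O(s^{-1})$ of degree at most $4$, linear in $e$, such that $E_\ell-(\ell^*B-B)$ is visible for every basic letter $\ell$.
\end{lemma}

\begin{proof}
If $A$ has bounded length, $c(A)$ is the rescaling of a field with moderate derivatives in $v$. So it is a cubic polynomial up to $O(s^3)$. For a relation $A$, (\ref{cocycle}) shows that $c(A)(x)$ is the difference of the readings of $t^x[A]$ and $t^x[\emptyset]$. Interpolation at these points $x$ gives $c(A)=O(\rho+s^3)$. The statement for probes then follows from (\ref{cocycle}).

Write $\approx$ for equality up to a visible field. The two sides of each identity above, and of each commutation relation, have the same $c$ in this sense. All the fields below are polynomials of degree at most $7$ up to $O(s^3)$, so we may compare coefficients. For $N_{ij}^*B$ this holds because each degree gained costs a factor $s$.

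With $\Delta_i=t_i^*-1$, commutation of translations gives $\Delta_iE_{t_j}\approx\Delta_jE_{t_i}$. Sum the cubic Taylor polynomials of the $E_{t_i}$ along the standard lattice path from $0$ to $x$. The result is a polynomial $B(x)$ of degree at most $4$, and $\Delta_iB\approx E_{t_i}$. Subtract $\ell^*B-B$ from each $E_\ell$. This does not change $c$ on closed words, and now $E_{t_i}\approx0$.

The relations with translations next give $\Delta_lE_{h_i}\approx0$ for all $l$. So $E_{h_i}\approx b_i$, a constant. Commutation of $h_i$ and $h_l$ gives $(1-h_l^*)b_i\approx(1-h_i^*)b_l$, whence $b_i\approx\gamma_i\partial_i$ for a scalar $\gamma_i$. Adding $-2\sum\gamma_i\partial_i$ to $B$, we get $E_{h_i}\approx0$. Similarly $E_{\sigma_{ij}}$ is, up to $\approx$, constant and invariant under all $h_l$. Hence $E_{\sigma_{ij}}\approx0$.

If a letter commutes with $t_l$ and $h_l$, then up to $\approx$ its error is independent of $y_l$ and has no $\partial_l$ component. Using also $h_i$, we get $E_{h_{i,a}}\approx\gamma_{i,a}y_i\partial_i$. The fifth-power relations then give $E_{h_{i,a}}\approx0$ by induction on $a$, the previous bound being divided by $5$ each time. Using $h_j$, we get
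$$
E_{N_{ij}}\approx F(y_i)\partial_i+G(y_i)y_j\partial_j.
$$
The relation with $t_i$ makes $F$ and $G$ constant. The relation with $h_i$ gives $F/2\approx2F$ and then $G\approx2G$. So $E_{N_{ij}}\approx0$. The inverse letters follow from the relations $\ell\ell^{-1}$.
\end{proof}

The second lemma says that whatever is visible can be cancelled.

\begin{lemma}\label{correct}
For every visible field $V$ there is a closed word $Z$, independent of $e$, with $c(Z)=-V+O(s^3)$. Its length is moderate and independent of $V$. Every prefix of $Z$ has a value of the form
\begin{equation}\label{prefix}
A_2\circ 2^{-j}\circ A_1,\qquad 1\leq2^j=O(s^{-12}).
\end{equation}
Here $A_1^{\pm1},A_2^{\pm1}$ are bounded, with their derivatives of each order, on bounded cubes, and each acts coordinate by coordinate outside a set of nine coordinates.
\end{lemma}

\begin{proof}
The words below depend on a choice of signs. Write $\equiv$ for equality up to $O(s^3)$ and up to a visible field which does not depend on these signs.

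Let $\sigma=\sigma_{01}\sigma_{23}\cdots$, whose value is $-\id$, and let $H_j=(h_0^{-1}\cdots h_{D-1}^{-1})^j$. Choose $j_0$ with $2^{-j_0}\leq s^4<2^{1-j_0}$. Fix a probe $\omega$, and put
$$
b=c(\omega)(0),\qquad \omega^+=\omega\,\sigma[\emptyset],\qquad \omega^-=\sigma[\omega],\qquad K_j=H_j[\sigma[\emptyset]].
$$
For $j_0\leq j\leq 3j_0$, Taylor's formula and (\ref{cocycle}) give
$$
c(H_j[\omega^\pm])=c(K_j)\pm2^jb+Dc(\omega)(0)\,y+O(s^3).
$$
The field $c(K_j)$ is a moderate sum of pull-backs of fields $c(\ell\ell^{-1})$ by diagonal matrices. The entries of each matrix have moduli at most $1$ and within a factor $2$ of one another. So $c(K_j)$ is a constant plus a visible field. As $\sigma^*$ reverses constants,
$$
c\big(H_j[\omega^\pm]\,\sigma[K_j]\big)\equiv\pm2^jb.
$$
Concatenating over $j$, we get closed words $S(\gamma)$ with $c(S(\gamma))\equiv\gamma b$. Here $\gamma=\sum\pm2^j$ is any odd multiple of $2^{j_0}$ with $|\gamma|<2^{3j_0+1}$.

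For distinct $i,i',i''$ put
$$
S_1(\gamma)=S(\gamma)\,\sigma_{ii'}[S(-\gamma)],\qquad S_2(\gamma)=S_1(\gamma)\,\sigma_{ii''}[S_1(-\gamma)].
$$
Then $c(S_2(\gamma))\equiv4\gamma b_i\partial_i$, where $b_i$ is the $i$-th coordinate of $b$. Since $\gamma b_is^{16}=O(s^3)$,
$$
c\big(w_Y[S_2(\gamma)]\,S_2(-\gamma)\big)\equiv4\gamma b_i(w_Y^*\partial_i-\partial_i)\equiv-4\gamma s^8b_i\,\partial_iY.
$$
Any monomial field $W$ of degree at most $7$ is a multiple of $\partial_i(y_iW)$. Also, $\gamma s^8$ approximates any moderate real number within $O(s^4)$, and $b_i=O(s^{-1})$. Concatenating over all $\omega,i,W$, we therefore get a closed word $Z$ with
$$
c(Z)=V_0+\sum_{\omega,i,W}\kappa_{\omega,i,W}\,c(\omega)(0)_i\,W+O(s^3).
$$
The moderate coefficients $\kappa$ may be prescribed freely, and the visible field $V_0$ does not depend on them.

Each Taylor coefficient of $V+V_0$ of degree at most $7$ is a linear functional of $e$ of size $O(\rho+s^3)$. Apply the Hahn--Banach theorem to the embedding $e\mapsto(\mbox{readings},s^3e)$. It writes this functional as a combination of readings with moderate coefficients, plus $O(s^3)$. This determines $\kappa$. The form of the prefixes is clear from the construction.
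\end{proof}

For $q=5,7$, a {\em $q$-register} is a polynomial of degree less than $80$ over the field with $q^{\lceil\log_5D\rceil}$ elements. Let $X_q$ be the set of $80$-tuples of $q$-registers. The set $X=X_5\times X_7$ has moderate size.

We now form words $\langle\ell\rangle$, called {\em blocks}. They have a common moderate length, which is a power of $5$, and each begins and ends with at least $|X|+3$ letters $o$. Between these letters $o$ we put $Z\ell$ if $\ell$ is basic, $o$ or $d^{-1}$. In $\langle d\rangle$ we put $d$ alone. The fields $\ell^*E_o$ are visible, so by the two lemmas we can choose the words $Z$ with
\begin{equation}\label{blocks}
c(\langle\ell\rangle)=\ell^*B-B+O(s^3)\quad(\ell\mbox{ basic or }o),\qquad c(\langle d^{-1}\rangle\langle d\rangle)=O(s^3).
\end{equation}

Next we describe the factors of $P$. Write $u=y_0$ and call the other coordinates {\em wires}. A {\em state} is a point $z$ with $u=0$ and all wires in $\{0,\dots,6\}$. Put $\delta=1/100$ and $R=201$. The {\em core} of $z$ is $z+Q_\delta$, and its {\em tube} is $z+[-\delta,2]\times[-\delta,\delta]^{D-1}$.

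Fix a smooth embedding $\alpha:[-11,11]\to(-\delta,8)$ with $\alpha(u)<u$ on $(0,1)$, with $\alpha(u)>u$ on $(1,3]$, and with
$$
\alpha(u)=u-u^R\ \ (|u|\leq\delta),\quad \alpha(u)=2u-1\ \ (|u-1|\leq\delta),\quad \alpha(u)=2+u/2\ \ (u\geq3).
$$
Fix also a smooth family of increasing embeddings $\beta_u:[-11,11]\to(-8,8)$ with the following properties, where $j\in\{0,\dots,6\}$ and $|v|\leq\delta$:
\begin{itemize}
\item if $u\leq2$, then $\beta_u[j-2\delta,j+2\delta]\subset(j-\delta,j+\delta)$;
\item $\beta_u(j+v)=j+v-v^R$ if $u\leq\delta$, and $\beta_u(j+v)=j+v/2$ if $|u-1|\leq\delta$;
\item $\beta_u(y)=y/2$ if $u\geq3$.
\end{itemize}

A {\em model step} involves a set $I\ni0$ of between $2$ and $11$ coordinates, which it is said to {\em touch}. It applies a {\em gate}, and then the map $(u,y_i)\mapsto(\alpha(u),\beta_u(y_i))$, $i\in I\setminus\{0\}$. A gate is an orientation-preserving diffeomorphism of $[-11,11]^I$ which is the identity for $u\geq3$. Besides the identity, we use three kinds.
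\begin{itemize}
\item A {\em digit gate} preserves $u$ and translates tubes onto tubes, according to a permutation of the values of three wires.
\item A {\em test} is given by a wire $y_i$ and a set of allowed digits. It changes only $u$ and never decreases it. It is the identity where $y_i$ is within $\delta$ of an allowed digit. It sends $u\geq-\delta$ into $u>2$ where $y_i$ is at least $2\delta$ away from all of them.
\item A {\em letter gate} is given by a letter and a flag wire. It preserves each core and each tube, changes $u$ only where $|u|<\delta$, and is the identity for $u\geq1/2$. On the core of $z$ it is the identity unless the flag is $1$. In that case it applies the letter to $v=y-z$ on a fixed neighborhood of $z$.
\end{itemize}
The letters $d^{\pm1}$ are applied by $D$ successive gates, one for each coordinate, each given by the exact formula for $|v|\leq\delta/3$. All these gates are obtained by cutting off isotopies. Up to naming the coordinates, they can be taken in a $C^\infty$-compact family independent of $D$.

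The {\em ideal action} of a model step near a state is that of its gate alone. It permutes the states and applies a letter, or nothing, to the displacement $v$.

\begin{lemma}\label{approx}
Fix $\eta>0$. For every model step there is a word, made of moderately many runs $\ell$ or $\ell^{1/s}$ of basic letters, whose value $G$ has the following properties. It involves only the coordinates in $I$. It is $\eta$-close to the model in $C^{R+1}$ on $[-11,11]^I$. Its $R$-jets at the states agree with those of the model up to $O(s^J)$. The prefixes of the word and their inverses are bounded, with their derivatives of each order, on bounded cubes.
\end{lemma}

\begin{proof}
The complete fields $\partial_i$, $y_i\partial_i$ and $y_iy_j\partial_j$ $(i\neq j)$ generate the Lie algebra of polynomial fields on $\R^I$. Indeed, brackets give successively $y_i\partial_j$, $y_i^2\partial_j$ and $y_i^2\partial_i$. Bracketing with the fields $y_ly_i\partial_i$ then gives $p\partial_j$ and $py_j\partial_j$ for every monomial $p$ free of $y_j$. Finally,
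$$
py_j^a\partial_j=[y_j^a\partial_i,\,y_ip\partial_j]-[y_j^ay_i\partial_i,\,p\partial_j].
$$

A model step is isotopic to the inclusion of the cube. Approximate the field generating the isotopy by polynomial fields, and use the product formulas for flows of sums and brackets. This approximates the model by finite compositions of flows of our generators.

The conjugates of the generators under such compositions span all $R$-jets of fields at any finite set. Composing flows of finitely many conjugates therefore gives a family through the identity which is a submersion onto these jets. With it we correct the jets at the states exactly. The same family serves for all nearby models. By compactness, the number of flows and their times are bounded.

It remains to write each flow as a word. Expanding the exponent in base $5$, the letters $h_{i,a}^{\pm1}$ give any bounded dilation up to $O(5^{-J^2})=O(s^J)$. Conjugating $t_i^{\pm1}$ and $N_{ij}^{\pm1/s}$ by dilations of $y_i$, and composing two of them, gives the other flows at any bounded time.
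\end{proof}

We call $G$ a {\em step}. We fix $\eta$ so small that the strict inequalities satisfied by the models hold for the steps with a uniform margin. We also require that, on cores, a step be within $|v_I|^R/10+O(s^J)$ of its model.

A {\em code} is a step, the {\em blank} or the {\em funnel}. We attach a word to each code.
\begin{itemize}
\item For a step, take the word of Lemma \ref{approx} and replace each run $\ell^j$ by $\langle\ell\rangle^j\langle o\rangle^{k-j}$.
\item For the funnel, take $\langle d^{-1}\rangle^k\langle d\rangle^k$.
\item For the blank, take the empty word.
\end{itemize}
Pad these words with copies of $\langle o\rangle^k$ to a common length $O(k)$ which is a power of $5$. In the variable $y$, the map $d^k$ is $y_i\mapsto y_i/\sqrt{1+y_i^2/81}$. So the value of the funnel is the identity on $Q_{8.5}$. By (\ref{cocycle}) and (\ref{blocks}), the word $A$ of a code with value $G$ satisfies
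\begin{equation}\label{code}
c(A)=G^*B-B+O(s)\qquad\mbox{on }Q_7.
\end{equation}
For the funnel this uses $c(A_1^kA_2^k)=\sum_{j<k}(A_1^j)^*c(A_1A_2)$, which holds whenever $A_1A_2$ is closed.

A {\em program} is a sequence of codes, with values $G_1,\dots,G_L$. We put $\Phi_\mu=G_\mu\circ\cdots\circ G_1$ and $P=\Phi_L$. Blanks and the funnel have trivial ideal action. Let $\ell_1\cdots\ell_m$ be the concatenation of the words of the codes, extended periodically. For $\tau\in\mathbb{Z}$ define
$$
\Theta_0(y)=sy,\qquad \Theta_\tau=\ell_\tau\circ\Theta_{\tau-1},
$$
the letters now acting on $v$. Thus $\Theta_m=sP$. The next proposition provides a program which executes its own word while hiding the clock $\tau$.

\begin{prop}\label{program}
There are a cyclic permutation $\pi$ of $X$, a function $\theta:X\to\{0,\pm1\}$ with sum $1$, and a program of moderate length with the following properties.
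\begin{enumerate}
\item[(i)] Blanks aside, the program begins with a step whose gate is the identity and a test of each wire, and ends with the funnel. The allowed states, called {\em sites}, are labelled bijectively as $z(\tau,x)$, $(\tau,x)\in\mathbb{Z}/m\times X$.
\item[(ii)] Its ideal action sends $z(\tau,x)+\Theta_\tau(y)$ to $z(\tau+\theta(x),\pi x)+\Theta_{\tau+\theta(x)}(y)$. On the way, it advances at most one letter and then goes back at most one letter.
\item[(iii)] The ideal action of the first $\mu$ codes sends $z(\tau,x)+\Theta_\tau(y)$ to $z'+A\circ\Theta_{\tau'-1}(y)$. Here $z'$ is a state, $|\tau'-\tau|\leq1$, and $A$ is $\id$, $\ell_{\tau'}$, or $d^{\pm1}$ applied to some of the coordinates. Let $S$ be a set of at most $70$ coordinates. The multiset of pairs $(A,z'|_S)$, over the sites with a given $\tau'$ mod $m$, depends only on $\mu$, $S$ and the letter $\ell_{\tau'}$.
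\end{enumerate}
\end{prop}

\begin{proof}
We use one fact repeatedly. Suppose a wire takes values in $\mathbb{F}_q$, $q=5$ or $7$. Applying an even permutation to it when $j$ conditions all hold is a product of at most $4j^2$ such operations with one condition each. This follows by halving the set of conditions, because every even permutation is a commutator of even permutations \cite{or}. Note that the translations of $\mathbb{F}_q$ are even.

{\em Masks.} Store the $160$ registers of $x=(x_5,x_7)$ by their coordinates over $\mathbb{F}_q$, one per wire. Assign distinct elements of each of the two finite fields to the wires. The {\em share} of a wire in a register is the first coordinate of the value of the register at that element. It is linear in the register. For a uniformly distributed register, any $80$ shares are independent and uniform.

A wire {\em $q$-masks} a digit if it holds this digit plus the sum of its shares in the eighty $q$-registers, mod $q$. The site $z(\tau,x)$ stores $x$, $5$-masks the base $5$ digits of $\tau-1$, and has all other wires $0$. We will have $m$ a power of $5$, so the sites form a product set, as (i) requires.

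We operate on masked digits in two ways.
\begin{enumerate}
\item[(1)] We mask or unmask a digit one share at a time. This is done only to the digit $0$ and to the digits of the name of the current letter.
\item[(2)] We add to a masked digit a function of two other masked digits and a flag. The amount to be added depends on two wires, their $160$ shares and the flag. We go through the values of these arguments and use the fact above.
\end{enumerate}
In both, each share is computed from its register on a scratch wire, used and erased. Only digit gates occur. With (2) we can carry out any computation, erasing intermediate results by running it backwards \cite{ben}.

{\em The circuit.} Choose $Y_5\subset X_5$ and $Y_7\subset X_7$ with $|Y_7||X_5|-|Y_5||X_7|=1$. Put $\theta(x)=1_{Y_7}(x_7)-1_{Y_5}(x_5)$. Between the tests and the funnel the program does the following.
\begin{enumerate}
\item[(a)] It computes the flag $1_{Y_7}(x_7)$ from the $7$-registers, and adds it to $\tau$. It looks up the name of $\ell_\tau$ and unmasks it. If the flag is $1$ it applies $\ell_\tau$, by going through the letter gates of all letters. Then it undoes the lookup and erases the flag. All computation on $\tau$ is $5$-masked.
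\item[(b)] It moves $\tau$ to $7$-masked wires.
\item[(c)] It repeats (a) with $5$ and $7$ exchanged, except that it applies $\ell_\tau^{-1}$, and subtracts the flag from $\tau$ afterwards instead of adding it first.
\item[(d)] It moves $\tau$ back.
\item[(e)] It advances the register digits like an odometer. This is $\pi$. By the fact above, it takes gates which change one register digit according to one other. Just before each such gate, it adds to each masked wire the coming change in its shares.
\end{enumerate}
This gives (ii), provided the lookup can be done.

{\em The lookup.} The digits of $\tau-1$ list the position of a code, of a run in its word, of a block in the run, and of a letter in the block. Once the code is known, the letter is found from tables of moderate size and one comparison.

To find the code, we give the program the form $F_0T_1F_1T_2F_2T_3F_3T_4F_4$. Let $\mathrm{tab}(i)$ list the $i$-th codes of $F_0,\dots,F_4$, for addresses $i<5^\nu$. The parts $T_j$ load and unload $\mathrm{tab}(\mbox{address})$ in (a) and (c). Each consists of one row for every $i$. The row compares the address with $i$ digit by digit, adds $\pm\mathrm{tab}(i)$ if they agree, and undoes the comparisons. Each operation (2) in a row depends on a single digit of $(i,\mathrm{tab}(i))$. After padding with blanks, the $a$-th code of the row therefore depends only on $j$, $a$ and one such digit.

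Pad the rows to a common length $a_0$, a power of $5$. Pad each $F_j$ to $5^\nu$ codes, put $a_0-1$ blanks after each of these, and append $16$ blank parts. A position in the program is now a triple $(\mbox{part},i,a)$. Its code is computed from the triple and $\mathrm{tab}(i)$ by going through all pairs $(\mbox{part},a)$. We include this computation in the $F_j$.

The $F_j$ do not depend on the contents of the table. As long as $\nu\leq(\log D)^2$, their lengths before padding are at most $D^C$, with $C$ independent of $\nu$. So we may take the least $\nu$ with $5^\nu\geq D^C$, write down the $F_j$, and then fill in the table. The program has moderate length. The number of wires it uses is at most a bounded multiple of $J$, which is less than $D-1$.

{\em Proof of} (iii). During (a) and (c), let $\tau'$ be the index of the letter looked up. At other times let it be the current clock. Call the $7$-registers public during (a), and the $5$-registers public during (c). For each $\tau'$, there is exactly one site for each current value of the registers. Once the public registers are fixed, these sites have the same $A$ and the same underlying digits. Moreover $A$ and the unmasked digits depend on $\tau'$ only through $\ell_{\tau'}$.

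Now fix all other registers too, except one of each non-public type. Choose these free registers so that they have no wire in $S$ and are not among the at most two being read. The register and scratch wires in $S$ are then constant, and depend on $\tau'$ only through $\ell_{\tau'}$. A wire undergoing (1) holds such a constant plus, possibly, its own free share. A masked wire holds its own free share plus some constant. The target of (2) holds a permutation of such a sum, and the permutation involves the free shares of only two other wires.

All these free shares are independent and uniform. Hence the masked wires in $S$ are uniform, and independent of one another and of the other wires in $S$, whatever digits they mask. This proves (iii).
\end{proof}

Fix this program, and put $n=m|X|=O(s^{-2})$. The sites form a single cycle $z_i=z(\tau_i,x_i)$, $0\leq i\leq n$. We lift the clock to integers, so that $\tau_0=0$, $\tau_{i+|X|}=\tau_i+1$ and $\tau_n=m$. Let $U$ be the union of the balls of radius $s^{1/2}$ about the sites.

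A vector field is {\em sparse} if it is a sum of fields each depending on at most $70$ coordinates. Put $\varepsilon=s^{50}$. A $C^r$ embedding $f:Q_{10}\to\R^D$ is {\em admissible} if the following hold.
\begin{enumerate}
\item[(A1)] We have $f=g_L\circ\cdots\circ g_1$, with $g_\mu$ within $s^{30}$ of $G_\mu$ in $C^1$ on $Q_{11}$ (on $Q_{8.5}$ for the funnel).
\item[(A2)] On $U$ we have
$$
f=P+DP\cdot\sum_{\mu=0}^L\Phi_\mu^*\xi_\mu+\zeta,
$$
with $\xi_\mu$ sparse on $Q_7$, $\|\xi_\mu\|_{C^{r+1}}\leq\varepsilon$ and $\|\zeta\|_{C^r}\leq\varepsilon s^{16}$.
\end{enumerate}
Every map sufficiently $C^r$-close to $P$ on $Q_{11}$ is admissible, with all $\xi_\mu=0$. The central point is that admissibility survives renormalization.

\begin{prop}\label{renorm}
If $f$ is admissible, there is a polynomial field $B'=O(\varepsilon/s)$ such that, with $\psi=z_0+s(\id+B')$, the map $f'=\psi^{-1}\circ f^n\circ\psi$ is admissible. For $0\leq i<n$, the map $f^i\circ\psi$ sends $Q_{10}$ within $O(s)$ of $z_i$, and its derivative on $U$ is $O(s)$.
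\end{prop}

\begin{proof}
Let $P_i$ be the ideal action near $z_i$, and put $\psi_i=z_i+\Theta_{\tau_i}$. Then $\psi_{i+1}=P_i\circ\psi_i$ and $\psi_n=\psi_0\circ P$. At the states, each step agrees with its ideal action to order $R-1$, up to $O(s^J)$. By induction, $\Phi_\mu$ is within $O(s^{80})$ of its ideal action $\Phi_{\mu,i}$ in $C^{r+2}$, on the ball of radius $3s^{1/2}$ about $z_i$. So (A2) gives
$$
P_i^{-1}\circ f=\id+\chi_i,\qquad \chi_i=\sum_\mu\Phi_{\mu,i}^*\xi_\mu+\zeta_i,\qquad \|\zeta_i\|_{C^r}=O(\varepsilon s^{16}).
$$

Near $U$, the map $\Theta_\tau/s$ has the form (\ref{prefix}), now with moderate bounds. Hence $\Theta_\tau=O(s)$ and $(D\Theta_\tau)^{-1}=O(s^{-13})$ in $C^{r+1}$. Conjugating by one factor at a time, we get
$$
\psi_{i+1}^{-1}\circ f\circ\psi_i=\id+\psi_i^*\chi_i+O(\varepsilon^2s^{-26})\qquad\mbox{in }C^r.
$$
Split $\chi_i$ into its Taylor polynomial of degree $r-1$ at $z_i$ and a remainder. The pull-backs of the polynomials have total $C^{r+1}$ norm $O(\varepsilon s^{-15})$. Those of the remainders have total $C^r$ norm $O(\varepsilon s^{r-15})=O(\varepsilon s^{17})$. We may thus compose the $n$ maps with no loss of derivatives. Since $\varepsilon^2s^{-30}<\varepsilon s^{17}$, we obtain near $U$
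\begin{equation}\label{first}
\psi_0^{-1}\circ f^n\circ\psi_0=P\circ\Big(\id+\sum_{i<n}\psi_i^*\chi_i+O(\varepsilon s^{17})\Big)\qquad\mbox{in }C^r.
\end{equation}
For the same reason, each field below may be replaced by its Taylor polynomial of degree $r-1$ before it is pulled back.

By Proposition \ref{program}(iii), the term of (\ref{first}) coming from $\xi_\mu$ and $z_i$ is
$$
\Theta_{\tau'-1}^*A^*\xi_\mu(z'+\cdot).
$$
Sum $A^*\xi_\mu(z'+\cdot)$ over $\mu$ and over the sites with a given $\tau'$ mod $m$. Because the $\xi_\mu$ are sparse, the result depends only on $\ell=\ell_{\tau'}$. Call its Taylor polynomial $e_\ell$. Then $e=(e_\ell)$ is an error of size $O(\varepsilon)$.

If every $\tau'$ lay in $[1,m]$, these terms would add up to $c(\ell_1\cdots\ell_m)$. The other values of $\tau'$ lie in the strings of letters $o$ at the two ends. There $\Theta_{\tau'-1}$ is $s\,\id$ instead of $sP$, or conversely. This changes the sum by $P^*B_1-B_1$, for a polynomial field $B_1=O(\varepsilon/s)$. By (\ref{code}) and telescoping, the sum is therefore
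$$
P^*B'-B'+\sum_\mu\Phi_\mu^*\xi'_\mu,\qquad B'=B+B_1,\qquad \|\xi'_\mu\|_{C^{r+1}}=O(\varepsilon s).
$$
The Taylor polynomials of the $\zeta_i$ also contribute terms of the form $\Phi_\mu^*(\cdot)$, of total size $O(s^{-15}\varepsilon s^{16})=O(\varepsilon s)$. We add them to the $\xi'_\mu$.

Each $\xi'_\mu$ is a sum of pull-backs of monomial fields of degree less than $r$ by prefixes of the word of one code. Such a prefix acts coordinate by coordinate outside a set of $11+9+9$ coordinates. So each term depends on at most $61$ coordinates, and $\xi_\mu'$ is sparse. Conjugation by $\id+B'$ removes $P^*B'-B'$, up to $O(\varepsilon^2s^{-30})$. This proves (A2) for $f'$, with a factor $s$ to spare in both bounds.

Now apply the estimate leading to (\ref{first}) to the iterates which execute one code, starting from $Q_{12}$ (from $Q_{8.5}$ for the funnel). During these iterates the clock leaves the code only to cross letters $o$. So their rescaled composition is within $O(\varepsilon s^{-15})=O(s^{35})$ of the value of the code. This gives (A1) for $f'$. The same estimates for partial compositions give the last assertions.
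\end{proof}

It remains to describe what an admissible map does outside the renormalization domain.

\begin{prop}\label{dyn}
An admissible $f$ sends $Q_{10}$ into its interior. It has a fixed sink and a hyperbolic saddle orbit of period $n$, both outside the cores. Every other full orbit in $Q_{10}$ converges to this sink or enters $\psi(Q_{10})$.
\end{prop}

\begin{proof}
We follow orbits through the maps $g_\mu$ of (A1). Every step touches $u$, and each application of $f$ touches every wire. Between two touches a coordinate moves by $O(s^{30})$, which the uniform margins absorb. In particular $f(Q_{10})\subset Q_9$, and $u>-\delta$ after the first step.

If $u\geq2$ at some moment, then $u$ increases until $u\geq3$. On the convex set $Q_{10}\cap\{u\geq3\}$, each step nearly halves distances in the coordinates it touches. So $f$ is a contraction of this set into its interior. This gives the sink.

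After the test of a wire, either $u>2$ or that wire is within $\delta$ of an allowed digit. Hence a full orbit not converging to the sink stays in the tubes, and follows the cycle of sites. If $u<1-\delta$ at some moment, it enters the cores and stays there. If $u>1+\delta$ at some moment, it reaches $u\geq2$.

Consider then the orbits with $|u-1|\leq\delta$ at all times. Along them each step is $C^1$-close to doubling $u-1$ and halving the displacements of the wires it touches. Solve the orbit equations backwards for $u$ and forwards for the wires. Use the supremum norm on bi-infinite sequences, giving a wire the weight $(1+\frac1{10L})^{-j}$ if it was last touched $j$ codes ago. The equations then define a contraction of the set of such sequences into itself. So there is exactly one such orbit, and it has period $n$. For the same reason the linearized equations have no nonzero bounded solution. So the orbit is hyperbolic, and it is a saddle because $u$ is expanded and the wires are contracted.

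Finally, take an orbit in the cores, and let $a$ bound its displacement $|v|$. A step which applies no letter leaves the touched coordinates bounded by $a-a^R/2+O(s^{30})$. Consider the subword $\langle d\rangle^k$ of the funnel. It starts with at least $|X|$ applications of $f$ in which only $o$ is executed. As $D$ is large, after them we may take $a\leq\delta/4$.

From then on, executing $d^{\pm1}$ replaces the bound $a$ by $d^{\pm1}(a)+O(s^{30})$. Indeed, $a^R$ and $d^{\pm1}(a)^R$ are within a factor $2$ of each other, so in each step the term $-v^R$ outweighs the approximation error. Within one block $\langle d\rangle$, the letters $d$ and $d^{-1}$ are executed alternately, beginning and ending with $d$. So the block replaces $a$ by $d(a)+O(s^{30})$. After $k$ blocks the displacement is at most
$$
d^k(\delta/4)+O(s^{28})<9s+O(s^{28}).
$$
Only blocks $\langle o\rangle$ remain. As in the previous proof, they move the rescaled point by $O(s^{35})$. So the orbit enters $\psi(Q_{10})$.
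\end{proof}

\begin{proof}[Proof of the Main Theorem]
It suffices to treat $r=32$, since the finer topologies allow fewer perturbations.

Suppose first that $\dim M=D$. Take a Morse--Smale diffeomorphism which equals $y\mapsto y/2$ on $Q_{22}$ in a chart about a sink. The map $P$ embeds $Q_{11}$ into its interior and preserves orientation. By the disc theorem \cite{hi}, there is an isotopy supported in the interior of $Q_{11}$ whose end $\Xi$ satisfies $\Xi(y/2)=P(y)$ on $Q_{11}$. Composing with $\Xi$, we get a smooth diffeomorphism $F_*$ equal to $P$ on $Q_{11}$.

Let $F$ be $C^r$-close to $F_*$. Outside $Q_{10}$, its chain recurrent set consists of the continuations of the other periodic orbits of the Morse--Smale diffeomorphism. Its restriction $f_0$ to $Q_{10}$ is admissible. Proposition \ref{renorm} gives admissible maps
$$
f_j=(\psi^{(j)})^{-1}\circ f_{j-1}^n\circ\psi^{(j)},\qquad j\geq1.
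$$
Put $C_0=Q_{10}$ and $C_j=\psi^{(1)}\circ\cdots\circ\psi^{(j)}(Q_{10})$. Then $F^{n^j}$ sends $C_j$ into its interior. If $i=i_1+i_2n+\cdots+i_jn^{j-1}$ in base $n$, then
$$
F^i(C_j)=(f_0^{i_1}\circ\psi^{(1)})\circ\cdots\circ(f_{j-1}^{i_j}\circ\psi^{(j)})(Q_{10}).
$$
By Proposition \ref{renorm}, these $n^j$ pieces are disjoint and have diameter at most $2^{-j}$. Hence
$$
K=\bigcap_{j\geq0}\ \bigcup_{0\leq i<n^j}F^i(C_j)
$$
is a Cantor set, on which $F$ is the $n$-adic adding machine.

If the forward orbit of a chain recurrent point meets a trapping region, then its whole orbit lies there. Apply this together with Proposition \ref{dyn} to each $f_j$ in turn. The chain recurrent set in $Q_{10}$ then consists of $K$ and, for each $j\geq0$, one sink of period $n^j$ and one hyperbolic saddle of period $n^{j+1}$. All these points are nonwandering, and $K$ contains no periodic point. Thus $F_*$ is $C^r$ star and has infinitely many sinks.

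Match the nonwandering points of $F_*$ and $F$ which are of the same kind and lie in pieces with the same labels. This bijection is a conjugacy. The periodic points are isolated in the nonwandering set, and the diameters of the pieces tend to zero, so it is a homeomorphism. Starting from $\xi_\mu=0$, the formulas in the proof of Proposition \ref{renorm} make each $\psi^{(j)}$ depend continuously on $F$. So do the sink and the saddle of each level. With the uniform bound on diameters, this shows that the conjugacy tends to the inclusion as $F\to F_*$. Thus $F_*$ is $C^r$ $\Omega$-stable.

Suppose next that $\dim M=D+1$. Carry out the construction on $S^D$, starting from the north--south map. The result is isotopic to the identity. Modify a Morse--Smale diffeomorphism of $M$ near a sink, by a compactly supported isotopy. Replace the sink by a source and a surrounding invariant sphere, which carries this map and attracts very strongly in the normal direction. An $r$-normally attracting compact manifold persists, as a $C^r$-close manifold, under $C^r$-small perturbations \cite{hps}. It contains all nearby recurrence. The conclusion therefore follows from the previous case.

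In both cases we have only modified a linear contraction by a compactly supported isotopy. For vector fields, take on a manifold of one more dimension a Morse--Smale field with an attracting periodic orbit whose return map is that contraction. Insert the isotopy in a flow box. Fields which are $C^r$-close have $C^r$-close return maps, and the conjugacies above suspend to the required equivalences. The rest of the nonwandering set consists of finitely many hyperbolic closed orbits.
\end{proof}

\end{document}
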